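\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\bk}{\mathbf k}
\newcommand{\sd}{\mathsf d}
\newcommand{\sa}{\mathsf a}
\newcommand{\sA}{\mathsf A}
\newcommand{\vol}{|\Lambda|}
\newcommand{\tk}{\langle\mathbf k\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title[The KPZ equation from two-dimensional systems at fixed coupling]{The KPZ equation as a scaling limit of two-dimensional driven diffusive systems at fixed coupling}
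\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a class of driven diffusive systems on the two-dimensional lattice, given by a Stochastic Burgers Equation with a general even convex flux. The local dynamics does not depend on any scaling parameter. We prove that on a torus of width $N$ and length $N(\log N)^{4/3}$, at times of order $N^2(\log N)^2$, the height profile converges to that of the one-dimensional KPZ equation. The initial condition is deterministic and may approximate any continuous profile. The nonlinearity of the limit is the second Hermite coefficient of the flux. Its viscosity and its noise are explicit, and are created entirely by two-dimensional superdiffusivity. This is a Hairer--Quastel theorem at the critical dimension, without weak asymmetry, in which the limit is nonlinear and the system starts far from equilibrium. The main new tool is a bound on non-equilibrium currents, which follows from convexity in the noise and Ehrhard's inequality.
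\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Nonlinear fluctuating hydrodynamics replaces a driven system with one conserved quantity by a nonlinear stochastic PDE, the Stochastic Burgers Equation (SBE). In one dimension this equation is known to be a scaling limit of many models, provided that a parameter of the dynamics is tuned with the scale. In two dimensions, scaling limits have recently been found for a fixed dynamics, but they are Gaussian.

The purpose of this paper is to obtain the \emph{nonlinear} equation from a \emph{fixed} two-dimensional dynamics, started from \emph{deterministic} data.

\subsection{Physical motivation and background}

Van Beijeren, Kutner and Spohn \cite{vBKS} modelled a driven diffusive system by
\begin{equation}\label{e:formal}
\partial_t u=\tfrac12\Delta u+\partial_1F(u)+\nabla\cdot\vec\xi ,
\end{equation}
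with $\vec\xi$ a space-time white noise, and kept only the quadratic part of $F$. In dimension two they predicted that the diffusivity along the drift diverges like $(\log t)^{2/3}$. For a regularised quadratic equation this was proved by Cannizzaro, Moulard and Toninelli \cite{CMT}, who also showed that the large-scale limit is a linear stochastic heat equation. Cannizzaro, Klose and Moulard \cite{CKM} extended that limit theorem to general $F$, and Moulard \cite{Mou} proved it for the asymmetric exclusion process.

In these theorems the nonlinearity determines a coefficient of the limit but does not appear in it. Moreover, the initial law is the invariant measure or has a density with respect to it. Thus they do not say whether the nonlinear equation ever describes the system, nor whether the description survives far from equilibrium.

Both questions can be answered in a strip. Suppose that the transverse width is $N$. Scales below $N$ are two-dimensional, and should raise the longitudinal viscosity to $D\asymp(\log N)^{2/3}$. Above this scale only the average over the width matters, and it should solve a one-dimensional SBE with viscosity $D$ and coupling $N^{-1/2}$. The three terms of that equation balance at length $D^2N$ and time $D^3N^2$. We prove that this picture is correct.

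\subsection{The model and main results}

For a large integer $N$, set
\[
n=\log N,\qquad N_1=\lfloor Nn^{4/3}\rfloor,\qquad \tau=N^2n^2,\qquad \sa=(N_1/N)^{1/2}\sim n^{2/3}.
\]
Let $\Lambda=\Z_{N_1}\times\Z_N$ and let $\bH$ be the space of real functions on $\Lambda$ with zero sum. Write $\nabla_i^\pm$ for the forward and backward differences and $\Delta=\sum_i\nabla_i^+\nabla_i^-$. Our version of \eqref{e:formal} is the equation on $\bH$
\begin{equation}\label{e:model}
du=\tfrac12\Delta u\,dt+\nabla_1^-J(u)\,dt+\nabla_1^-dB^1+\nabla_2^-dB^2,
\end{equation}
where the $B^i(x)$ are independent standard Brownian motions. The current is $J_x(u)=\mathsf F(u_x,u_{x+e_1})$, with
\begin{equation}\label{e:flux}
\mathsf F(a,b)=\int_0^1\E\,F\big((1-s)a+sb+\sqrt{2s(1-s)}\,Z\big)\,ds
\end{equation}
and $Z$ a standard Gaussian variable. This discretisation makes the standard Gaussian measure $\nu$ on $\bH$ invariant. For quadratic $F$ it is that of Sasamoto and Spohn \cite{SS}.

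\begin{assumption}[On the nonlinearity]\label{a:F}\leavevmode
\begin{enumerate}
\item[(a)] $F$ is smooth and even, its derivatives of every positive order are bounded, and $c_2(F):=\E F''(Z)\neq0$.
\item[(b)] $F$ is convex and $|F'|\le1$.
\end{enumerate}
\end{assumption}

An example is $F(y)=\sqrt{1+y^2}$, the function from which the KPZ equation was originally derived.

For $u\in\bH$ let $\Pi u(x_1)=N^{-1}\sum_{x_2}u(x_1,x_2)$. Let $\mathsf H[u]$ be the function on $\Z_{N_1}$ with zero sum and $\nabla_1^-\mathsf H[u]=\Pi u$. We regard functions on $\Z_{N_1}$ as piecewise linear functions of $y=x_1/N_1\in\T=\R/\Z$. The rescaled height profile is
\[
h^N(t)=\sa^{-1}\,\mathsf H[u_{\tau t}]\in C(\T).
\]
Its limit will be given by the KPZ equation
\begin{equation}\label{e:KPZ}
\partial_th=\frac{\sd}2\,\partial_y^2h+\frac{c_2(F)}2\,(\partial_yh)^2+\sqrt{\sd}\,\xi,
\qquad \sd=\Big(\frac{3\,c_2(F)^2}{4\pi}\Big)^{2/3}.
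\end{equation}
For $g\in C(\T)$ we denote by $\mathfrak h^g(t)$ the Cole--Hopf solution of \eqref{e:KPZ} with initial condition $g$, minus its spatial mean. In other words, it is the mean-zero part of $\frac{\sd}{c_2(F)}\log\mathcal Z_t$, where
\[
\partial_t\mathcal Z=\tfrac{\sd}{2}\partial_y^2\mathcal Z+c_2(F)\,\sd^{-1/2}\mathcal Z\xi,\qquad \mathcal Z_0=e^{c_2(F)g/\sd}.
\]
Its derivative in $y$ is the solution of the one-dimensional SBE.

\begin{theorem}\label{t:main}
Let $F$ satisfy Assumption \ref{a:F} and let $g\in C(\T^2)$. Start \eqref{e:model} from $u_0=\nabla_1^-\varphi^N$, where $\varphi^N$ is deterministic and
\[
\max_{x\in\Lambda}\big|\sa^{-1}\varphi^N(x)-g(x_1/N_1,x_2/N)\big|\longrightarrow0 .
\]
Set $\bar g(y)=\int_\T g(y,y')\,dy'$. Then, for all $t_1,\dots,t_j>0$,
\[
\big(h^N(t_1),\dots,h^N(t_j)\big)\Longrightarrow\big(\mathfrak h^{\bar g}(t_1),\dots,\mathfrak h^{\bar g}(t_j)\big)\qquad\text{in }C(\T)^j,\ \text{as }N\to\infty .
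\]
\end{theorem}

In particular the flat configuration $u_0=0$ leads to the flat solution of the KPZ equation. The theorem is deduced from the following one, which needs neither convexity nor any restriction on the size of $F'$.

\begin{theorem}\label{t:stat}
Let $F$ satisfy Assumption \ref{a:F}(a) and let $u_0$ have law $\nu$. If $t_i^N\to t_i$ are nonnegative times, then $(h^N(t_i^N))_{i\le j}\Rightarrow(\mathfrak h^{\beta}(t_i))_{i\le j}$ in $C(\T)^j$. Here $\beta$ is a Brownian bridge minus its spatial mean, independent of $\xi$.
\end{theorem}

\subsection{Discussion of the main results}

Only the domain depends on $N$ in \eqref{e:model}. After rescaling, the microscopic longitudinal Laplacian carries the factor $\tau/N_1^2\sim n^{-2/3}$, and the variance of the longitudinal noise carries the same factor. Both disappear. The viscosity and the noise in \eqref{e:KPZ} are produced by the nonlinearity, and $\sd\,n^{2/3}$ is the diffusivity found in \cite{CMT} at time $N^2$ for the coupling constant $c_2(F)/2$. The nonlinearity itself survives, with the Hermite coefficient that appears in \cite{HQ,CKM}. So all three coefficients of the limit are determined by the single number $c_2(F)$.

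The initial conditions of Theorem \ref{t:main} are singular with respect to $\nu$, and at time one the relative entropy is still of the order of the volume. This is a real obstacle. Heuristically, the missing fluctuations at each of the $\log N$ small scales lower the mean current for a while, and together they shift the height by an amount of order $\sa$. The theorem holds because this shift is nearly constant in space, which a bound on the entropy alone does not show.

We also state what is not proved. We work on a torus, we do not follow the spatial mean of the height, and the invariant measure is still explicit. Assumption \ref{a:F}(b) is used in an essential way for deterministic data.

\subsection{Comparison to the literature}

\emph{Convergence to the KPZ equation.} After the work of Bertini and Giacomin \cite{BG}, the equation was derived for general even nonlinearities by Hairer and Quastel \cite{HQ} and Hairer and Xu \cite{HX}, and at stationarity by Gubinelli and Perkowski \cite{GP16}. Yang \cite{Yang} reached continuous initial data by combining energy solutions with a comparison principle, and our final step is of the same kind. These works are one-dimensional, and the coupling in them vanishes with the scale. Here the width plays the role of the small parameter, but at small scales the system remains strongly coupled.

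\emph{The critical dimension.} The exponent $2/3$ was first obtained by Yau \cite{Yau}. The closest results to ours are the Gaussian limits in \cite{CMT,CKM,Mou}. The Ansatz of Section \ref{s:ansatz} is a variant of the one in \cite{CMT}, and we use it as a fluctuation--dissipation relation in the spirit of \cite{LY,Mou}. That the higher Hermite components of $F$ are negligible is the main point of \cite{CKM}. Since our model and geometry are different, we prove all these estimates directly. A wide separation of scales in the Ansatz keeps the proofs short.

\emph{Convexity.} By Ehrhard's inequality \cite{Ehr}, a convex function of a Gaussian vector has a convex Gaussian quantile function. This fact was exploited by Paouris and Valettas \cite{PV} to prove deviation inequalities. We use it to transfer fluctuation bounds from a stationary process to a non-stationary one.

\subsection*{Organisation of the article}
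Section \ref{s:prelim} fixes notation. Section \ref{s:micro} treats the generator and the comparison principle. Section \ref{s:proof} contains the proofs of the two theorems, and the appendix contains a variance estimate.

\section{Preliminaries}\label{s:prelim}

\subsection{Notations and Fock spaces}

Constants $C$, and those implicit in $\lesssim$, depend only on $F$ unless stated otherwise. We write $|\cdot|$ and $|\cdot|_\infty$ for the Euclidean and supremum norms, $u(\phi)=\sum_xu_x\phi_x$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. The lattice heat semigroup is $P_r=e^{r\Delta/2}$.

A \emph{momentum} is a nonzero $k\in(\frac{2\pi}{N_1}\Z\times\frac{2\pi}{N}\Z)\cap(-\pi,\pi]^2$, and momenta are added modulo $2\pi$. We set
\[
\xi_k=\vol^{-1/2}\sum_xu_xe^{-ik\cdot x},\qquad\omega_i(k)=2(1-\cos k_i),\qquad\omega=\omega_1+\omega_2\asymp|k|^2 .
\]
For $\kappa\ge1/N$ there are at most $C\vol\kappa^2$ momenta with $|k|\le\kappa$. Treating the line $k_2=0$ separately, one finds
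\begin{equation}\label{e:sums}
\frac1{\vol}\sum_k\frac1{\lambda+\omega(k)}\lesssim n\quad\text{for }\lambda\ge\frac1\tau,\qquad\qquad\frac1{\vol}\sum_k\frac1{\omega(k)}\lesssim n^2 .
\end{equation}
The \emph{slow} momenta are those with $k_2=0$ and $|k_1|\le1/N$. They span a subspace $\cW\subset\bH$ of dimension $O(n^{4/3})$, with orthogonal projection $\Pi_0$. Every other momentum has $\omega(k)\gtrsim N^{-2}$.

An element of the $m$-th Wiener chaos of $\nu$ is written $\sum_\bk g(\bk)\wick{\xi_{k^1}\cdots\xi_{k^m}}$, with $g$ symmetric. We call $k^1,\dots,k^m$ its \emph{legs}. We let $a_k=\partial/\partial\xi_k$, so that its adjoint $a_k^*$ adds a leg $k$. The gradient on $\bH$ is denoted by $\partial$.

\subsection{Gaussian inequalities}

We use the following standard facts about $\nu$; see \cite{Bog}. For $p\ge2$:
\begin{itemize}
\item a polynomial of degree $m$ satisfies $\|G\|_p\le(p-1)^{m/2}\|G\|_2$;
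\item a smooth function satisfies $\|G-\E G\|_p\lesssim\sqrt p\,\||\partial G|\|_p$, and hence $\|G\|_p\le\|G\|_2+C\sqrt p\,\mathrm{Lip}(G)$ for Lipschitz $G$;
\item the logarithmic Sobolev inequality holds.
\end{itemize}

Ehrhard's inequality has the following consequence \cite{Ehr,Bog,PV}. If $X$ is a continuous convex function of a Gaussian element of a separable Banach space, then $X$ has the law of $\mathsf q(Z)$ for a convex nondecreasing function $\mathsf q$. Therefore one high moment of the upper tail controls all lower centred moments.

\begin{lemma}\label{l:Ehr}
For such $X$ and $2\le q\le p$, we have $\|X-\E X\|_q\lesssim\sqrt{q/p}\;\|(X-\E X)_+\|_p$.
\end{lemma}

\begin{proof}
Normalise so that $\E X=0$ and $\|X_+\|_p=1$, and let $z_0=\sqrt p$. Since $\mathbb P(Z>2z_0)\ge e^{-Cp}$, we have $\mathsf q(2z_0)\lesssim1$. Since $\E X_-=\E X_+\le1$, we have $\mathsf q(0)\ge-2$. By convexity, the slope of $\mathsf q$ on $(-\infty,z_0]$ is at most $(\mathsf q(2z_0)-\mathsf q(z_0))/z_0\lesssim1/z_0$. H\"older's inequality on $\{Z>z_0\}$ then gives
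\[
\|\mathsf q(Z)-\mathsf q(0)\|_q\lesssim\sqrt{q/p}+\mathbb P(Z>z_0)^{1/q-1/p}\lesssim\sqrt{q/p}+e^{-p/(2q)}\lesssim\sqrt{q/p}.\qedhere
\]
\end{proof}

\section{Analysis of the microscopic equation}\label{s:micro}

\subsection{The generator}

Equation \eqref{e:model} is a uniformly elliptic diffusion on $\bH$ with smooth Lipschitz drift. Its generator is $L=S+A$. Here $S=S_1+S_2$ is the generator of the linear equation, $-S_i$ multiplies a kernel by $\frac12\sum_j\omega_i(k^j)$, and
\[
AG=-\sum_xJ_x\,(\nabla_1^+\partial G)_x .
\]
We put $\Gamma(G,G')=\nabla^+\partial G\cdot\nabla^+\partial G'$ and $\Gamma(G)=\Gamma(G,G)$. We also set $\|G\|_{H^{\pm1}}^2=\langle G,(-S)^{\pm1}G\rangle$, with the scalar product of $L^2(\nu)$. Thus $\E\Gamma(G)=2\|G\|_{H^1}^2$ for real $G$.

Let $V'=F$, and let $Y_s$ be the argument of $F$ in \eqref{e:flux}. Gaussian integration by parts gives
\[
\tfrac{d}{ds}\E V(Y_s)=(b-a)\,\E F(Y_s)+(\partial_a-\partial_b)\,\E F(Y_s).
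\]
Integrating in $s$, we get $(\partial_a-\partial_b)\mathsf F-(a-b)\mathsf F=V(b)-V(a)$. This telescopes along each row, so $A$ is antisymmetric in $L^2(\nu)$. Hence $\nu$ is invariant, and the time reversal of the stationary process solves \eqref{e:model} with $-F$ in place of $F$.

Set $u_{x,s}=(1-s)u_x+su_{x+e_1}$. Under $\nu$ the variable $u_{x,s}+\sqrt{2s(1-s)}Z$ has variance $v=1-1/\vol$ for every $s$. Therefore
\begin{equation}\label{e:Herm}
J_x=\sum_{m\text{ even}}\frac{c_m}{m!}\int_0^1\wick{u_{x,s}^m}\,ds,\qquad c_m=\E F^{(m)}(\sqrt vZ),\qquad\sum_m\frac{m\,c_m^2v^m}{m!}\lesssim1 .
\end{equation}
We abbreviate $c=c_2$, which tends to $c_2(F)$, and we write $\hat J(\phi)=\sum_x\phi_x(J_x-c_0)$.

Let $A^{(m)}$ be the part of $A$ that comes from the $m$-th term of \eqref{e:Herm}. Let $b=b_{x,s}=(1-s)\partial_x+s\partial_{x+e_1}$. Then $\wick{u_{x,s}^m}=\sum_j\binom mj(b^*)^jb^{m-j}$ and $\frac{d}{ds}b=(\nabla_1^+\partial)_x$. For polynomials $G,G'$ this yields
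\begin{equation}\label{e:Am}
\langle G',A^{(m)}G\rangle=-c_m\sum_{\substack{j+j'=m+1\\ j,j'\ge1}}\frac1{j!\,j'!}\sum_x\int_0^1\Big\langle b^jG',\frac d{ds}\big(b^{j'}G\big)\Big\rangle\,ds .
\end{equation}
Since $b_{x,1}=b_{x+e_1,0}$, we may integrate by parts in $s$ without boundary terms. This is why the term $j=0$ is absent. In particular $A^{(2)}=A_++A_-$, with $A_-=-A_+^*$ and
\begin{equation}\label{e:Aplus}
A_+=\frac{c}{2\sqrt{\vol}}\sum_{\ell,\ell'}\big(1-e^{-i(\ell_1+\ell_1')}\big)\,\mu(\ell,\ell')\,a_\ell^*a_{\ell'}^*a_{\ell+\ell'} .
\end{equation}
Here $\mu(\ell,\ell')=\int_0^1(1-s+se^{i\ell_1})(1-s+se^{i\ell'_1})\,ds$, so that $|\mu|\le1$ and $\mu=1+O(|\ell|+|\ell'|)$.

\subsection{The It\^o trick and a first bound on the current}

Let $u$ be stationary and let $G_s$ be smooth, with derivatives of polynomial growth. Add It\^o's formulas for $u$ and for its time reversal, and apply the Burkholder--Davis--Gundy inequality. This gives the It\^o trick of \cite{GJ13}: for $p\ge2$,
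\begin{equation}\label{e:Ito}
\Big\|\sup_{t'\le t}\Big|\int_0^{t'}SG_s(u_s)\,ds\Big|\Big\|_p\lesssim\sqrt p\,\Big(\int_0^t\|\Gamma(G_s)^{1/2}\|_p^2\,ds\Big)^{1/2}.
\end{equation}
In particular, for centred $r$, the $L^2$ norm of $\sup_{t'\le t}|\int_0^{t'}r(u_s)\,ds|$ is at most $C\sqrt t\,\|r\|_{H^{-1}}$.

\begin{lemma}\label{l:bare}
Let $0<t\le\tau$ and $\lambda=1/t$. Then $\langle\hat J(\phi),(\lambda-S)^{-1}\hat J(\phi)\rangle\lesssim n|\phi|^2$. Moreover, for the stationary process and $p\ge2$,
\[
\Big\|\int_0^t\hat J(P_{t-r}\phi)(u_r)\,dr\Big\|_p\lesssim\sqrt{pnt}\,|\phi|+pt\,|\phi|_\infty .
\]
\end{lemma}

\begin{proof}
By Minkowski's inequality we may fix $s$ in \eqref{e:Herm} when estimating quadratic forms. Let $X_m$ be the component of $\hat J(\phi)$ in the $m$-th chaos, $m\ge2$. Let $C_r(x)$ be the covariance of $u_{0,s}$ at time $0$ and $u_{x,s}$ at time $r$ under the linear dynamics. Then $|C_r|\le v$ and $\sum_xC_r(x)^2\le\vol^{-1}\sum_ke^{-r\omega(k)}$, so
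\[
\langle X_m,e^{rS}X_m\rangle=\frac{c_m^2}{m!}\sum_{x,x'}\phi_x\phi_{x'}C_r(x-x')^m\le\frac{c_m^2v^{m-2}}{m!}\,\frac{|\phi|^2}{\vol}\sum_ke^{-r\omega(k)} .
\]
By \eqref{e:sums} and \eqref{e:Herm}, $\sum_mm\langle X_m,(\lambda-S)^{-1}X_m\rangle\lesssim n|\phi|^2$. This proves the first claim.

Let $\Xi=(\lambda-S)^{-1}\hat J(\phi)$ and $\mathcal E=(\lambda|\partial\Xi|^2+\Gamma(\Xi))^{1/2}$. The same bound gives $\E\mathcal E^2\lesssim n|\phi|^2$. By Mehler's formula,
\[
\partial^2\Xi=\int_0^\infty e^{-\lambda r}P_r\,\big(e^{rS}\partial^2\hat J(\phi)\big)\,P_r\,dr .
\]
The operator norm of $\partial^2\hat J(\phi)$ is $O(|\phi|_\infty)$, and that of $\nabla^+P_r$ is at most $r^{-1/2}$. Hence $\mathcal E$ has Lipschitz constant $O(\sqrt t\,|\phi|_\infty)$, and
\[
\|\mathcal E\|_p\lesssim\sqrt n\,|\phi|+\sqrt{pt}\,|\phi|_\infty .
\]
Now write $\hat J(\phi)=-S\Xi+\lambda\Xi$, and do the same for each $P_{t-r}\phi$, whose norms are at most those of $\phi$. Apply \eqref{e:Ito} to the first term. For the second use $\|\Xi\|_p\lesssim\sqrt{pt}\,\|\mathcal E\|_p$.
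\end{proof}

\subsection{Comparison and convexity}

Let $z$ solve \eqref{e:model} without the term $J$, with the same noise and initial condition as $u$. Then
\begin{equation}\label{e:theta}
u=z+\nabla_1^-\theta,\qquad\text{where}\qquad\dot\theta=\tfrac12\Delta\theta+J(z+\nabla_1^-\theta),\quad\theta_0=0 .
\end{equation}
We write $\theta_t[u_0]$ when the initial condition matters.

\begin{lemma}\label{l:convex}
Suppose that Assumption \ref{a:F} holds.
\begin{enumerate}
\item[(i)] If $u,u'$ are driven by the same noise and $u_0'=u_0+\nabla_1^-\varphi$, then $|\mathsf H[u'_t]-\mathsf H[u_t]|_\infty\le2|\varphi|_\infty$ for all $t$.
\item[(ii)] For every $t$ and $x$, the variable $\theta_t(x)$ is a convex Lipschitz function of $(u_0,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:flux}, $\mathsf F$ is convex and $|\partial_a\mathsf F|,|\partial_b\mathsf F|\le\frac12$. At a site $x$, the right-hand side of the equation for $\theta$ has derivatives $\frac12+\partial_b\mathsf F$, $\frac12-\partial_a\mathsf F$ and $\frac12$ with respect to $\theta_{x+e_1}$, $\theta_{x-e_1}$ and $\theta_{x\pm e_2}$. All are nonnegative. So the system is cooperative and satisfies the comparison principle.

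For (i), we have $u'=u+\nabla_1^-\varphi_t$, where $\dot\varphi=\frac12\Delta\varphi+J(u+\nabla_1^-\varphi)-J(u)$. This system is cooperative too, and constants solve it. Hence $|\varphi_t|_\infty\le|\varphi|_\infty$. The difference of the heights is $\Pi\varphi_t$ minus its mean.

For (ii), the right-hand side is jointly convex in $(z,\theta)$. A convex combination of two solutions is therefore a supersolution for the same combination of the paths $z$. Finally, $z$ is a continuous linear function of $(u_0,B)$, and Gronwall's lemma gives the Lipschitz property.
\end{proof}

\section{Proof of the main results}\label{s:proof}

\subsection{Main ideas and roadmap}

At stationarity we replace a polynomial $G$ of the slow modes by a corrected polynomial $G+\Psi$. On it, $L$ acts like a one-dimensional Burgers generator with viscosity $D\sim\sd\,n^{2/3}$ (Sections \ref{s:ansatz} and \ref{s:nonquad}). For linear $G$ this produces the viscosity and the noise. For quadratic $G$ it improves the It\^o trick by a factor $D$, which is what is needed to control the Burgers drift (Section \ref{s:stat}).

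For deterministic data we study an initial layer of duration $N^2n^{8/5}\ll\tau$ (Section \ref{s:layer}). By Jensen's inequality, the integrated current $\theta$ lies below a conditional expectation of its stationary counterpart. The gap between their means is $O(n)$, which is larger than $\sa$. However, Lemma \ref{l:Ehr} divides this gap by the square root of a large exponent. As a result the slow modes hardly move during the layer, and the entropy dissipation becomes so small that all other modes reach equilibrium in total variation. The comparison principle then reduces Theorem \ref{t:main} to Theorem \ref{t:stat} (Section \ref{s:end}).

\subsection{The Ansatz}\label{s:ansatz}

In Sections \ref{s:ansatz}--\ref{s:stat} we use only Assumption \ref{a:F}(a). Set
\[
K=e^{(\log n)^3},\qquad M=\lceil4\log n\rceil,\qquad D(\kappa)=\Big(1+\frac{3c^2}{4\pi}\log\frac1\kappa\Big)^{2/3},\qquad D=D(1/N).
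\]
Then $D\sim\sd\,n^{2/3}$, while $(CMn)^{CM}=K^{o(1)}$ and $K=N^{o(1)}$. Let $\sA$ be the sum of $A_-$ and of the part of \eqref{e:Aplus} in which both $\ell$ and $\ell'$ are slow. Note that $\sA$ changes sign with $F$.

\begin{proposition}\label{p:ansatz}
Let $G$ belong to the first or to the second chaos and have only slow legs. There is a polynomial $\Psi$, depending linearly on $G$, such that $\Theta=G+\Psi$ satisfies
\begin{equation}\label{e:FDT}
L\Theta=DSG+\sA G+r
\end{equation}
and, if $\|G\|_{H^1}=1$,
\begin{equation}\label{e:FDTb}
\|r\|_{H^{-1}}^2+\big|\|\Theta\|_{H^1}^2-D\big|\lesssim(\log n)^C\sqrt D,\qquad\|\Psi\|_2\lesssim\sqrt D\,N/K .
\end{equation}
If $\Theta_k$ corresponds to $G=\xi_k$, then $\Gamma(\Theta_k,\Theta_{k'})$ has mean zero unless $k'=-k$, and
\begin{equation}\label{e:QV}
\mathrm{Var}\,\Gamma(\Theta_k,\Theta_{k'})\le K^{-1}\omega(k)\omega(k').
\end{equation}
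\end{proposition}

We now construct $\Psi$. For a family of legs let $\tk=\max(1/N,|k^1|,\dots,|k^m|)$. Let $B$ be the part of \eqref{e:Aplus} that, acting on legs $\bk$, creates a pair with
\[
K\tk\le|\ell|,|\ell'|\le1/K .
\]
(From here to the end of Section \ref{s:nonquad}, the letter $B$ denotes this operator.) Write $\mathcal D$ for multiplication by $D(\tk)$, and define
\[
\sigma=-\mathcal DS_1-S_2,\qquad\psi_0=G,\qquad\psi_{j+1}=\sigma^{-1}B\psi_j,\qquad\Psi=\sum_{j=1}^M\psi_j .
\]
For $j\ge1$, the two legs of $\psi_j$ created last lie between $K/N$ and $1/K$ in size, and exceed all the others by a factor $K$. We call them the \emph{top pair}.

\begin{lemma}\label{l:diag}
On chaoses of order at most $M+2$ with all legs at most $1/K$, the following operators are multipliers and satisfy, for $\alpha\in\{1,2\}$,
\begin{align}
B^*\sigma^{-1}B&=\big(\mathcal D-1+O(\log K)\big)(-S_1),\label{e:d1}\\
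B^*\sigma^{-2}\mathcal D^{\alpha/2}(-S_1)B&\le\big(\alpha^{-1}+K^{-1/2}\big)\,\mathcal D^{\alpha/2}(-S_1).\label{e:d2}
\end{align}
\end{lemma}

\begin{proof}
The pair removed by $B^*$ must be the two largest legs, so it is the pair created by $B$. For any multiplier $f$, the operator $B^*fB$ is therefore multiplication by
\[
\frac12\sum_j\omega_1(k^j)\,\frac{c^2}{\vol}\sum_{\ell+\ell'=k^j}|\mu(\ell,\ell')|^2f(\ell,\ell',\bk\setminus k^j),
\]
where the inner sum runs over the pairs allowed in $B$.

The old legs and the lattice spacing are $O(|\ell|/K)$, and $|\ell|\le1/K$. Hence we may replace $|\mu|$ by $1$, $\sigma$ by $D(|\ell|)\ell_1^2+\ell_2^2$ and $-S_1$ by $\ell_1^2$. We may also replace the inner sum by an integral over $K\tk\le|\ell|\le1/K$. Together these changes cost an additive error $O(n^C/K)$.

The integrals of $(D\cos^2+\sin^2)^{-1}$ and $\cos^2(D\cos^2+\sin^2)^{-2}$ over the circle are $2\pi D^{-1/2}$ and $\pi D^{-3/2}$. Also $-\kappa D'(\kappa)=c^2/(2\pi\sqrt{D(\kappa)})$. If the annulus is not empty, the two integrals, multiplied by $c^2/(2\pi)^2$, are thus
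\[
D(K\tk)-D(1/K)\qquad\text{and}\qquad\alpha^{-1}\big(D(K\tk)^{\alpha/2}-D(1/K)^{\alpha/2}\big).
\]
It remains to note that $D(\kappa)-D(K\kappa)=O(\log K)$, and that $D(\kappa)=1+O(\log K)$ for $\kappa\ge K^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ansatz}]
Let $\|G\|_{H^1}=1$ and $e_j=\langle\psi_j,-S_1\psi_j\rangle$. Since $\mathcal DG=DG$, iterating \eqref{e:d2} with $\alpha=1$ and with $\alpha=2$ gives
\begin{equation}\label{e:ej}
e_j\lesssim\sqrt D\quad(j\le M),\qquad e_M\lesssim2^{-M}D\lesssim n^{-2}.
\end{equation}

\emph{Norms.} Let $s_j=\langle\psi_j,\sigma\psi_j\rangle$, so that $s_0=D$. We have $s_{j+1}=\langle\psi_j,B^*\sigma^{-1}B\psi_j\rangle$ and $\sigma=-S+(\mathcal D-1)(-S_1)$. By \eqref{e:d1},
\[
\|\psi_j\|_{H^1}^2=s_j-s_{j+1}+O(e_j\log K)\quad(j<M),\qquad\|\psi_M\|_{H^1}^2=s_M+O(De_M).
\]
The $\psi_j$ lie in different chaoses, so summing gives the estimate on $\|\Theta\|_{H^1}$. The bound on $\|\Psi\|_2$ follows because $-S\gtrsim K^2/N^2$ on the support of $\Psi$.

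\emph{The identity.} We have $B\psi_j=\sigma\psi_{j+1}$. By \eqref{e:d1}, $S\psi_j-B^*\psi_{j+1}=-\sigma\psi_j+\varepsilon_jS_1\psi_j$ for a multiplier $\varepsilon_j=O(\log K)$. The terms containing $\sigma$ telescope, and $-\sigma\psi_0=DSG$. Hence \eqref{e:FDT} holds with $r=r_1+r_2+r_3+r_4$, where
\begin{align*}
r_1&=\sum_{j<M}\varepsilon_jS_1\psi_j-(\mathcal D-1)S_1\psi_M,\\
r_2&=(A^{(2)}-\sA-B)G+\sum_{1\le j<M}(A_+-B)\psi_j+A_+\psi_M,\\
r_3&=\sum_{1\le j\le M}(A_-+B^*)\psi_j,\qquad\qquad r_4=(A-A^{(2)})\Theta .
\end{align*}
By \eqref{e:ej}, $\|r_1\|_{H^{-1}}^2\lesssim M(\log K)^2\sqrt D+D^2e_M$, which is of the required size.

\emph{The term $r_2$.} Here a leg of $\bk$ is split into a pair $(\ell,\ell')$. On the resulting legs $-S\gtrsim|\ell|^2+\tk^2$. For $j=0$ this is because one of the new legs is not slow. Symmetrisation is a contraction, so the $j$-th term has squared $H^{-1}$ norm at most
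\[
CM^Ce_j\,\sup_\bk\frac1{\vol}\sum_\ell\frac1{|\ell|^2+\tk^2}.
\]
For $j<M$ the pairs allowed in $B$ are excluded, so $|\ell|\le2K\tk$ or $|\ell|\ge1/(2K)$, and the supremum is $O(\log K)$. For $j=M$ it is $O(n)$. We conclude by \eqref{e:ej}.

\emph{The term $r_3$.} Now two legs other than the top pair are merged. If $\bk$ denotes the legs after merging, then one of the merged legs is at most $2\tk/K$, and a leg of size comparable to $\tk\gtrsim K/N$ remains. With $g$ the kernel of $\psi_j$, the new kernel is bounded by
\[
CM^C\,\vol^{-1/2}\,\tk\sum_i\ \sum_{|\ell|\le2\tk/K}|g(\ell,k^i-\ell,\bk\setminus k^i)| .
\]
The inner sum has $O(\vol\tk^2/K^2)$ terms. The Cauchy--Schwarz inequality gives $\|r_3\|_{H^{-1}}\lesssim M^CK^{-1}\|\Psi\|_{H^1}$.

The term $r_4$ is estimated in Lemma \ref{l:nonquad}, and the assertions about $\Gamma$ are proved in Appendix \ref{s:app}.
\end{proof}

\subsection{Estimates for the non-quadratic part of the generator}\label{s:nonquad}

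\begin{lemma}\label{l:nonquad}
In the above setting, $\|r_4\|_{H^{-1}}^2\lesssim M\sqrt D$.
\end{lemma}

\begin{proof}
Let $\bar u$ be the projection of $u$ on the momenta $|k|\le1/K$. Then $\Theta$ is a polynomial in $\bar u$ of degree at most $M+2$. We treat $\E[r_4|\bar u]$ and the remainder separately.

\emph{Step 1: the conditional expectation.} Let $G'$ be a polynomial in $\bar u$ of degree at most $d$. Plancherel's identity in $x$ turns $b^jG'$ into a sum over $j$ momenta with a prescribed total. We apply the Cauchy--Schwarz inequality to the $j-1$ free momenta, each of which takes $O(\vol K^{-2})$ values. This gives
\begin{align*}
\sum_x\Big\|\frac d{ds}b^jG'\Big\|_2^2&\le C^jd^{j-1}K^{-2(j-1)}\|G'\|_{H^1}^2&&(j\ge1),\\
\sum_x\|b^jG'\|_2^2&\le C^jn^2d^{j-1}K^{-2(j-2)}\|G'\|_{H^1}^2&&(j\ge2).
\end{align*}
In the first line, the derivative contributes a factor $\sum_i|k^i|$. In the second, we weight one free momentum by $\omega$ and use \eqref{e:sums}.

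Now use \eqref{e:Am} with $m\ge4$ and $G=\Theta$. Only test polynomials of degree at most $M+m+2$ matter. One of $j,j'$ is at least $2$, and we move the derivative in $s$ to the other factor. Since $|c_m|\le C^m\sqrt{m!}$, we obtain
\[
\|\E[r_4|\bar u]\|_{H^{-1}}\le\sum_{m\ge4}\frac{C^mn\,(M+m+2)^{m/2}}{\sqrt{m!}\;K^{m-2}}\,\|\Theta\|_{H^1}\le K^{-1}\|\Theta\|_{H^1}.
\]

\emph{Step 2: the remainder.} Let $X=r_4-\E[r_4|\bar u]$ and $f=-\nabla_1^+\partial\Theta$. Thus $f$ is a function of $\bar u$, and $\E|f|^2=2\sum_je_j\lesssim M\sqrt D$. Let $S_>$ be the part of $S$ acting on $u^>=u-\bar u$. Since $-S_>\le-S$ and $X$ is centred given $\bar u$,
\[
\|X\|_{H^{-1}}^2\le\int_0^\infty\langle X,e^{rS_>}X\rangle\,dr .
\]
As before we may fix $s$ in \eqref{e:Herm}. Expanding in $u^>$,
\[
X=\sum_{j\ge1}\frac1{j!}\sum_xf_x\,\rho_j(x)\,\wick{(u^>_{x,s})^j},\qquad\rho_j(x)=\sum_{m\ge4\vee j}\frac{c_m}{(m-j)!}\wick{\bar u_{x,s}^{\,m-j}} .
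\]
The variance of $\bar u_{x,s}$ is $O(K^{-2})$, so $\|\rho_1(x)\|_4+\|\rho_2(x)\|_4\lesssim K^{-2}$. Let $v_>=1-O(K^{-2})$ be the variance of $u^>_{x,s}+\sqrt{2s(1-s)}Z$. For $j\ge3$, the $\rho_j(x)$ are the Hermite coefficients of the Lipschitz function $F(\bar u_{x,s}+\cdot)$ for this variance. Hence $\sum_{j\ge3}\rho_j(x)^2v_>^j/j!\lesssim1$ uniformly in $\bar u$.

Let $C_r^>(x)$ be the space-time covariance of $u^>_{x,s}$ under $S_>$. Then $|C^>_r|\le v_>$, and both $|C_r^>|_\infty$ and $\sum_xC_r^>(x)^2$ are $O((1+r)^{-1})$. The terms $j\ge3$ therefore contribute at most
\[
C\,\E|f|^2\int_0^\infty\sum_x|C_r^>(x)|^3\,dr\lesssim\E|f|^2 .
\]
For $j=1,2$ we use that $S_>$ has spectral gap of order $K^{-2}$. By H\"older's inequality and hypercontractivity, these terms contribute at most
\[
CK^2\sum_x\E\big[f_x^2(\rho_1(x)^2+\rho_2(x)^2)\big]\lesssim3^MK^{-2}\,\E|f|^2 .\qedhere
\]
\end{proof}

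\subsection{The stationary limit: proof of Theorem \ref{t:stat}}\label{s:stat}

We first use the Ansatz to improve \eqref{e:Ito}.

\begin{lemma}\label{l:effIto}
Let $u$ be stationary, and let $X$ belong to the second chaos and have only slow legs. For $t\ge N^2/K^2$,
\[
\Big\|\int_0^tX(u_s)\,ds\Big\|_2^2\lesssim\frac tD\,\|X\|_{H^{-1}}^2 .
\]
\end{lemma}

\begin{proof}
Let $G=(-DS)^{-1}X$. Let $(\Psi,r)$ and $(\hat\Psi,\hat r)$ be given by Proposition \ref{p:ansatz} for $F$ and for $-F$. Add It\^o's formula for $G+\Psi$ along $u$ to that for $G+\hat\Psi$ along the reversed process. The terms $\pm\sA G$ and the boundary values of $G$ cancel, and we are left with
\[
2\int_0^tX\,ds=\mathcal M_t+\hat{\mathcal M}_t+\int_0^t(r+\hat r)\,ds+(\Psi-\hat\Psi)(u_0)-(\Psi-\hat\Psi)(u_t).
\]
Here $\mathcal M$ and $\hat{\mathcal M}$ are the forward and backward martingales. By \eqref{e:FDTb} and \eqref{e:Ito}, every term on the right has second moment $O(tD\|G\|_{H^1}^2)$. Finally, $\|G\|_{H^1}=D^{-1}\|X\|_{H^{-1}}$.
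\end{proof}

We identify the limit with the following result of Gubinelli and Perkowski \cite{GP18}, in its periodic version. It concerns the energy solutions of \cite{GJ14,GJ13}. Fix an even mollifier $\chi$ whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. Let $\chi_R$ be its rescaling at frequency $R$.

\begin{theorem}[\cite{GP18}]\label{t:GP}
Let $Y,\cA$ be continuous processes on $[0,T]$ with values in the distributions on $\T$, such that each $Y_t$ is a mean-zero white noise. Suppose that for all smooth $\phi$:
\begin{enumerate}
\item[(i)] $Y_t(\phi)-Y_0(\phi)-\frac\sd2\int_0^tY_s(\phi'')\,ds-\cA_t(\phi)$ is a martingale in the filtration of $(Y,\cA)$, with quadratic variation $\sd\,t\|\phi'\|_{L^2}^2$, and the same holds for $(Y_{T-t},\cA_{T-t}-\cA_T)$;
\item[(ii)] $\cA(\phi)$ has zero quadratic variation;
\item[(iii)] $\cA_t(\phi)=-\frac{c_2(F)}2\lim_{R\to\infty}\int_0^t\int_\T(\chi_R*Y_s)^2\phi'\,dy\,ds$.
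\end{enumerate}
Then $Y$ has the law of $\partial_y\mathfrak h^\beta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:stat}]
For $m\in\Z\setminus\{0\}$ let $k=(2\pi m/N_1,0)$ and $Y^{N,m}_t=\Theta_k(u_{\tau t})$. Our choice of scales gives
\begin{equation}\label{e:scales}
\tau D\,\omega(k)\to\sd\,(2\pi m)^2,\qquad\frac{\tau\,(1-e^{-ik_1})}{\sqrt{\vol}}\to2\pi im,\qquad\frac{\tau}{D\vol}\to\frac1\sd .
\end{equation}
By \eqref{e:FDTb}, $Y^{N,m}_t-\xi_k(u_{\tau t})\to0$ in $L^2$, uniformly in $t$. It\^o's formula and \eqref{e:FDT} give
\[
Y^{N,m}_t=Y^{N,m}_0-\frac{\tau D\omega(k)}2\int_0^tY^{N,m}_s\,ds+\cA^{N,m}_t+\mathcal M^{N,m}_t+o(1),\qquad\cA_t^{N,m}=\int_0^{\tau t}\sA\xi_k\,ds .
\]
The error tends to $0$ in $L^2$, uniformly on $[0,T]$. Indeed, we can use \eqref{e:Ito}, and $\tau\|r\|_{H^{-1}}^2\lesssim_m(\log n)^CD^{-1/2}$. By \eqref{e:FDTb}, \eqref{e:QV} and \eqref{e:scales}, the brackets of the martingales $\mathcal M^{N,m}$ and $\mathcal M^{N,m'}$ converge in $L^2$ to $\sd(2\pi m)^2t\,\mathbf 1_{m'=-m}$. So these martingales converge jointly to Brownian motions.

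Write $\sA\xi_k=X_R+X_R^\perp$, where $X_R$ is obtained by multiplying each leg $(2\pi j/N_1,0)$ by the $j$-th Fourier coefficient of $\chi_R$. For $R\ge C|m|$, formula \eqref{e:Aplus} shows that
\[
\|\tau X_R\|_2\lesssim|m|\sqrt R,\qquad\|X_R^\perp\|_{H^{-1}}^2\lesssim\frac{m^2}{\vol R}.
\]
By Lemma \ref{l:effIto} and \eqref{e:scales}, for $t\ge n^{-3}$,
\begin{equation}\label{e:BG}
\Big\|\int_0^{\tau t}X_R^\perp\,ds\Big\|_2\lesssim|m|\sqrt{t/R}.
\end{equation}
Choose $R=\max(C|m|,t^{-1/2})$. If $t\le n^{-3}$ then $X_R^\perp=0$, because there are only $O(n^{4/3})$ slow momenta. In both cases stationarity gives
\[
\|\cA^{N,m}_{s+t}-\cA^{N,m}_s\|_2\lesssim|m|^{3/2}t^{3/4}\qquad(t\le1).
\]
Hence each $\cA^{N,m}$, and then each $Y^{N,m}$, is tight in $C([0,T])$.

Take a subsequential limit, jointly in $m$. The bounds are polynomial in $m$, so the limits are the Fourier coefficients of continuous distribution-valued processes $Y$ and $\cA$. Each $Y_t$ is a mean-zero white noise. The forward part of (i) follows from the above decomposition. The backward part follows from the same argument for the reversed process: its nonlinearity is $-F$, and its corrected modes have the same limit $Y$. The exponent $3/4$ gives (ii). For fixed $R$, \eqref{e:scales} identifies the limit of $\int_0^{\tau t}X_R\,ds$, and then \eqref{e:BG} gives (iii).

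By Theorem \ref{t:GP}, $Y$ has the law of $\partial_y\mathfrak h^\beta$. The $m$-th Fourier coefficient of $h^N(t)$ is $(1+o(1))\,\xi_k(u_{\tau t})/(2\pi im)$. Moreover, the law of $h^N(t)$ is that of a centred Gaussian random walk bridge, so it is tight in $C(\T)$. The theorem follows.
\end{proof}

\subsection{The initial layer}\label{s:layer}

From now on the whole of Assumption \ref{a:F} is in force. Let $\eta$ have law $\nu$. In this subsection $u_0$ is the orthogonal projection of $\eta$ on the span of an arbitrary symmetric set of momenta, possibly empty. The law of the solution is then translation invariant, so $\E\theta_t(x)$ does not depend on $x$. Put
\[
\gamma(t)=c_0t-\E\,\theta_t[0](x).
\]
Since $\E\,\theta_t[\eta](x)=c_0t$, Lemma \ref{l:convex} and Jensen's inequality give
\begin{equation}\label{e:Jensen}
\theta_t[u_0]\le\E\big[\theta_t[\eta]\,\big|\,u_0,B\big],\qquad0\le c_0t-\E\,\theta_t[u_0](x)\le\gamma(t).
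\end{equation}

\begin{lemma}\label{l:gap}
For $t\le\tau$ we have $\gamma(t)\lesssim n$.
\end{lemma}

\begin{proof}
Let $\bar\theta_t$ be the spatial average of $\theta_t$. It is the time integral of the spatial average of $J$. The solution started from $0$ has $\E u_t=0$. By the Markov property and Jensen's inequality, $\E\bar\theta_{t+s}[0]\ge\E\bar\theta_t[0]+\E\bar\theta_s[0]$. So $\gamma$ is nonnegative and subadditive, and with $\lambda=1/t$,
\[
\gamma(t)\le\frac2t\int_0^t\gamma(s)\,ds\lesssim\lambda\int_0^\infty e^{-\lambda s}\gamma(s)\,ds .
\]
The function $\alpha\mapsto\E\bar\theta_s[\alpha\eta]$ is convex, so $\gamma(s)$ is at most its derivative at $\alpha=1$. Differentiating the Gaussian density, this derivative is $\E[Q(\eta)\bar\theta_s[\eta]]$, where $Q(\eta)=|\eta|^2-\dim\bH$. Therefore
\[
\gamma(t)\lesssim\frac{\langle Q,(\lambda-L)^{-1}\hat J(1)\rangle}{\vol}\le\frac{\|(\lambda-S)^{-1/2}Q\|_2\,\|(\lambda-S)^{-1/2}\hat J(1)\|_2}{\vol}.
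\]
The second inequality holds because $A$ is antisymmetric. By \eqref{e:sums} and Lemma \ref{l:bare}, both norms are $O(\sqrt{n\vol})$.
\end{proof}

For $\phi\ge0$, the variable $\theta_t[u_0](\phi)$ is a convex function of a Gaussian element. Combining \eqref{e:Jensen} with Lemmas \ref{l:gap} and \ref{l:Ehr}, we obtain the key estimate: for $t\le\tau$ and $2\le q\le p$,
\begin{equation}\label{e:key}
\big\|\theta_t[u_0](\phi)-\E\,\theta_t[u_0](\phi)\big\|_q\lesssim\sqrt{\frac qp}\,\Big(n\sum_x\phi_x+\big\|\theta_t[\eta](\phi)-\E\,\theta_t[\eta](\phi)\big\|_p\Big).
\end{equation}
By \eqref{e:theta}, the last random variable is $\int_0^t\hat J(P_{t-r}\phi)\,dr$ along the stationary process. It is therefore controlled by Lemma \ref{l:bare}.

Let $t_\star=N^2n^{8/5}$, and let $\mu_t$ be the law of $u_t$. For a probability measure $\mu=f\nu$, write $H(\mu)=\int\log f\,d\mu$ and $\cI(\mu)=\frac12\int\Gamma(\log f)\,d\mu$.

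\begin{proposition}\label{p:layer}
Uniformly in the set of momenta defining $u_0$:
\begin{enumerate}
\item[(i)] $\E\big|\mathsf H[\Pi_0u_t]-\mathsf H[\Pi_0u_0]\big|_\infty\lesssim(\log n)^2n^{13/20}=o(\sa)$ for $t\le2t_\star$;
\item[(ii)] $H(\mu_{t_\star})\lesssim n^{23/15}=o(t_\star/N^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\phi_R$ be the uniform probability on $R$ consecutive columns $\{x_1\}\times\Z_N$. Take $R=\lfloor Nn^{13/10}\rfloor\le N_1$ and $p=n^{7/10}$. Then $|\phi_R|^2=|\phi_R|_\infty=1/(RN)$, and Lemma \ref{l:bare} gives
\[
\big\|\theta_t[\eta](\phi_R)-\E\,\theta_t[\eta](\phi_R)\big\|_p\lesssim\sqrt{\frac{pnt}{RN}}+\frac{pt}{RN}\lesssim n .
\]
Next, $\phi_1-\phi_R=\nabla_1^+\zeta$ with $|\zeta|^2\le R/N$. By \eqref{e:theta}, $\theta_t(\phi_1-\phi_R)=(z_t-u_t)(\zeta)$. For the stationary process both $z_t$ and $u_t$ have law $\nu$, so this variable is centred and has $L^p$ norm $O(\sqrt{pR/N})=O(n)$.

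We may now apply \eqref{e:key} to $\phi_1$. For the process started from $u_0$ and $2\le q\le p$, it gives
\[
\|\Pi\theta_t(x_1)-\E\,\Pi\theta_t(x_1)\|_q\lesssim\sqrt q\,n^{13/20}.
\]
By \eqref{e:theta},
\[
\mathsf H[\Pi_0u_t]-\mathsf H[\Pi_0u_0]=\mathsf H[\Pi_0(z_t-z_0)]+\Pi_0\theta_t .
\]
At each point, the first term is a centred Gaussian variable of variance at most
\[
\frac C{\vol}\sum_{k_2=0}\frac{1\wedge t\omega(k)}{\omega(k)}\lesssim\frac{\sqrt t}N\lesssim n^{4/5}.
\]
The second term is the convolution of $\Pi\theta_t-\E\,\Pi\theta_t$ with a Dirichlet kernel, whose $\ell^1$ norm is $O(\log n)$. Thus at each point the sum has $L^q$ norm $O(\sqrt q\,n^{13/20}\log n)$.

This sum is a trigonometric polynomial of degree at most $n^{4/3}$. By Bernstein's inequality, its supremum is at most $Cn^{4/(3q)}$ times its normalised $\ell^q$ norm. Taking $q=\log n$ proves (i).

(ii) Let $0\le\phi\le1$ and $t\le\tau$. Apply \eqref{e:key} with $q=2$ and $p=n\vol/t$, which is at least $2$. With Lemma \ref{l:bare} this gives $\mathrm{Var}\,\theta_t(\phi)\lesssim nt\vol$. Sines and cosines are differences of two such functions $\phi$, and $\E\theta_t$ is constant in space. Hence \eqref{e:theta} yields
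\begin{equation}\label{e:modes}
\E|\xi_k(u_t)|^2\lesssim1+nt\,\omega(k).
\end{equation}

Along the linear dynamics the entropy decreases at rate $\cI$, and $\cI$ is nonincreasing. Therefore $H(\mu_t)\le\frac t2\cI(\mu_t)+H(\mu_te^{tS/2})$. By convexity of the entropy and the explicit Gaussian kernel,
\[
H(\mu_te^{tS/2})\le\frac12\sum_k\Big(e^{-t\omega(k)/2}\,\E|\xi_k(u_t)|^2-\log\big(1-e^{-t\omega(k)/2}\big)\Big).
\]
By \eqref{e:modes}, the right-hand side is at most
\[
C\big(n+\log_+(1/t)\big)\sum_ke^{-t\omega(k)/4}\lesssim w(t):=n\Big(\frac{\vol}t+\frac{N_1}{\sqrt t}\Big).
\]
For the full dynamics, since $A$ is antisymmetric, we have the usual dissipation inequality
\begin{equation}\label{e:diss}
H(\mu_{t'})+\int_t^{t'}\cI(\mu_s)\,ds\le H(\mu_t),\qquad0<t<t' .
\end{equation}
Consequently $d\big(t^2H(\mu_t)\big)\le\big(2tH(\mu_t)-t^2\cI(\mu_t)\big)\,dt\le Ct\,w(t)\,dt$.

For fixed $N$, we have $H(\mu_t)=O(\log(1/t))$ as $t\to0$. Indeed, by Girsanov's theorem the entropy of $\mu_t$ relative to the law of $z_t$ is $O(t)$, and the density of the latter with respect to $\nu$ is $O(t^{-\vol/2})$. So we can integrate from $0$ and obtain $H(\mu_t)\lesssim w(t)$. Finally, $w(t_\star)\lesssim n^{23/15}$, whereas $t_\star/N^2=n^{24/15}$.
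\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:end}

Subtracting from $\varphi^N$ its average over each row does not change $u_0$. So we may assume that $\int g(y,y')\,dy=0$ for all $y'$. Fix $\delta>0$. In what follows, constants may depend on $g$ and $\delta$, except those that multiply $\delta$.

\emph{Step 1: randomising the initial condition.} Choose a trigonometric polynomial within $\delta$ of $g$, with frequencies $1\le|m_1|\le R$ and $|m_2|\le R$. Let $u_0^\circ$ be the projection of $\eta$ on the corresponding momenta $(2\pi m_1/N_1,2\pi m_2/N)$. Write $u_0^\circ=\nabla_1^-\varphi^\circ$, with $\varphi^\circ$ in the same span.

The Fourier coefficients of $\varphi^\circ/\sa$ are Gaussian, with variances tending to $(2\pi m_1)^{-2}$. Hence the event
\[
E=\Big\{\max_x\big|\sa^{-1}\varphi^\circ(x)-g(x_1/N_1,x_2/N)\big|\le2\delta\Big\}
\]
has probability bounded below as $N\to\infty$. Let $u^E$ be the solution started from $u_0^\circ$ conditioned on $E$, and let $\mu_t^E$ be its law at time $t$. By Lemma \ref{l:convex}(i), for large $N$ the rescaled heights of $u$ and $u^E$ stay within $6\delta$ of each other at all times.

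\emph{Step 2: the fast modes reach equilibrium.} The law $\mu_t$ of the unconditioned solution is a mixture of $\mu_t^E$, with weight $\mathbb P(E)$, and of another probability measure. It follows that $\mathbb P(E)H(\mu^E_t)\le H(\mu_t)+\log2$. By Proposition \ref{p:layer}(ii) and \eqref{e:diss} applied to $u^E$, there is a deterministic time $t'\in[t_\star,2t_\star]$ such that
\[
N^2\,\cI(\mu^E_{t'})\lesssim n^{-1/15}.
\]
Condition on the slow modes and apply the logarithmic Sobolev inequality to the remaining ones, which all have $\omega\gtrsim N^{-2}$. Together with Pinsker's inequality, this shows that the law of $u^E_{t'}$ is at total variation distance $o(1)$ from that of
\[
\Pi_0u^E_{t'}+\eta^\perp .
\]
Here $\eta^\perp$ is an independent standard Gaussian vector in $\cW^\perp$.

\emph{Step 3: the slow modes do not move.} For large $N$ we have $\mathsf H[\Pi_0u^E_0]=\Pi\varphi^\circ$, and $\sa^{-1}\Pi\varphi^\circ$ is within $2\delta+o(1)$ of $\bar g$. Proposition \ref{p:layer}(i) remains valid after conditioning on $E$. Hence, with probability tending to one,
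\[
\big|\sa^{-1}\mathsf H[\Pi_0u^E_{t'}]-\bar g\big|_\infty\le3\delta .
\]

\emph{Step 4: comparison with the stationary process.} Let $\tilde u$ be the stationary process conditioned on the event $|\sa^{-1}\mathsf H[\Pi_0\tilde u_0]-\bar g|_\infty\le\delta$. This event involves only the slow modes, so the other modes of $\tilde u_0$ can be taken equal to $\eta^\perp$. Then $\tilde u_0$ and $\Pi_0u^E_{t'}+\eta^\perp$ differ by $\nabla_1^-$ of a function that is bounded by $4\delta\sa$, with probability tending to one. By the Markov property, Step 2 and Lemma \ref{l:convex}(i), we can couple the processes so that, with probability tending to one,
\[
\sup_{s\ge0}\ \sa^{-1}\big|\mathsf H[u^E_{t'+s}]-\mathsf H[\tilde u_s]\big|_\infty\le8\delta .
\]

Under $\nu$, the functions $\sa^{-1}\mathsf H[\Pi_0\eta]$ and $\sa^{-1}\mathsf H[\eta]$ are both tight in $C(\T)$, and their difference tends to $0$ at each point in $L^2$. So they converge jointly to the same $\beta$. The event $\{|\beta-\bar g|_\infty\le\delta\}$ has positive probability, and its boundary is a null set for all but countably many $\delta$. We take $\delta$ outside this countable set.

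Since $t'/\tau\to0$, Theorem \ref{t:stat} shows that the rescaled heights of $\tilde u$ at the times $\tau t_i-t'$ converge jointly to $(\mathfrak h^\beta(t_i))_i$, conditioned on this event. On this event, the comparison principle for the stochastic heat equation gives $|\mathfrak h^\beta(t)-\mathfrak h^{\bar g}(t)|_\infty\le2\delta$.

Altogether, the Prokhorov distance between the laws of $(h^N(t_i))_i$ and $(\mathfrak h^{\bar g}(t_i))_i$ is at most $16\delta+o(1)$. Letting $\delta\to0$ completes the proof. \qed

\appendix
\section{Concentration of the quadratic variation}\label{s:app}

We prove the last assertion of Proposition \ref{p:ansatz}. Take $G=\xi_k/\sqrt{\omega(k)}$. All the operators in the construction conserve the sum of the legs. So $\Theta_k$ has total momentum $k$, and $\E\Gamma(\Theta_k,\Theta_{k'})=0$ unless $k+k'=0$.

Let $g_j$ be the kernel of $\psi_j$, and set $\tilde g_j(\bk)=\big(\sum_i\omega(k^i)\big)^{1/2}|g_j(\bk)|$. The kernel $g_j$ is a sum of at most $M^{CM}$ terms, one for each choice of the leg to be split at each step and of the final order of the legs. In each term, the legs are parametrised by the momenta $\ell^1,\dots,\ell^j$, one from each created pair, and $|\ell^i|\ge K/N$.

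At the $i$-th step, the vertex in \eqref{e:Aplus} is at most $C\vol^{-1/2}$ times the square root of $\sum\omega$ over the old legs. For the new legs, $(\sum\omega)^{1/2}/\sigma\lesssim1/|\ell^i|$. So the square of the contribution of each term to $\tilde g_j$ is at most
\[
C^M\prod_{i=1}^j\frac1{\vol\,|\ell^i|^2}.
\]
Each factor is at most $K^{-2}$, and its sum over $\ell^i$ is $O(n)$.

Consider the sum of the legs in a nonempty proper subset. It contains some $\ell^i$ with coefficient $\pm1$: take the last step at which the subset separates the descendants of the two created legs. Prescribing this sum therefore determines one $\ell^i$ in terms of the others. Hence, for $1\le d\le j$ and every $P$,
\begin{equation}\label{e:atoms}
\sum_\bk\tilde g_j(\bk)^2\le K^{o(1)},\qquad\sum_{\bk\,:\,k^1+\dots+k^d=P}\tilde g_j(\bk)^2\le K^{-2+o(1)} .
\end{equation}

Let $\psi'_{j'}$ be the corresponding term for $k'$, with weighted kernel $\tilde g'_{j'}$, and assume by symmetry that $j\ge j'$. By the product formula for Wiener chaoses, $\Gamma(\psi_j,\psi'_{j'})$ is a linear combination of contractions over $d\ge1$ legs, with coefficients at most $M^{CM}$. The non-constant terms have $d\le j$.

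In such a contraction, the free legs of either factor determine the total momentum $P$ of the contracted legs. By the Cauchy--Schwarz inequality and \eqref{e:atoms}, the squared $\ell^2$ norm of its kernel is at most
\[
\sum_P\Big(\sum_{k^1+\dots+k^d=P}\tilde g_j^{\,2}\Big)\Big(\sum_{k^1+\dots+k^d=-P}\tilde g_{j'}'^{\,2}\Big)\le K^{-2+o(1)} .
\]
The number of terms, their coefficients and the factorials in the chaos norms are all $K^{o(1)}$. This proves \eqref{e:QV}. \qed

\begin{thebibliography}{vBKS85}

\bibitem[BG97]{BG} L.~Bertini and G.~Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183 (1997), 571--607.

\bibitem[Bog98]{Bog} V.~I.~Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.

\bibitem[CKM26]{CKM} G.~Cannizzaro, T.~Klose and Q.~Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945 (2026).

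\bibitem[CMT25]{CMT} G.~Cannizzaro, Q.~Moulard and F.~Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344 (2025).

\bibitem[Ehr83]{Ehr} A.~Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53 (1983), 281--301.

\bibitem[GJ13]{GJ13} M.~Gubinelli and M.~Jara. Regularization by noise and stochastic Burgers equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013), 325--350.

\bibitem[GJ14]{GJ14} P.~Gon\c{c}alves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014), 597--644.

\bibitem[GP16]{GP16} M.~Gubinelli and N.~Perkowski. The Hairer--Quastel universality result at stationarity. \emph{RIMS K\^oky\^uroku Bessatsu} B59 (2016), 101--115.

\bibitem[GP18]{GP18} M.~Gubinelli and N.~Perkowski. Energy solutions of KPZ are unique. \emph{J. Amer. Math. Soc.} 31 (2018), 427--471.

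\bibitem[HQ18]{HQ} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6 (2018), e3.

\bibitem[HX19]{HX} M.~Hairer and W.~Xu. Large scale limit of interface fluctuation models. \emph{Ann. Probab.} 47 (2019), 3478--3550.

\bibitem[LY97]{LY} C.~Landim and H.-T.~Yau. Fluctuation-dissipation equation of asymmetric simple exclusion processes. \emph{Probab. Theory Related Fields} 108 (1997), 321--356.

\bibitem[Mou26]{Mou} Q.~Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847 (2026).

\bibitem[PV18]{PV} G.~Paouris and P.~Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46 (2018), 1441--1454.

\bibitem[SS09]{SS} T.~Sasamoto and H.~Spohn. Superdiffusivity of the 1D lattice Kardar--Parisi--Zhang equation. \emph{J. Stat. Phys.} 137 (2009), 917--935.

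\bibitem[vBKS85]{vBKS} H.~van Beijeren, R.~Kutner and H.~Spohn. Excess noise for driven diffusive systems. \emph{Phys. Rev. Lett.} 54 (1985), 2026--2029.

\bibitem[Yan23]{Yang} K.~Yang. Hairer--Quastel universality in non-stationarity via energy solution theory. \emph{Electron. J. Probab.} 28 (2023), 1--26.

\bibitem[Yau04]{Yau} H.-T.~Yau. $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. \emph{Ann. of Math.} 159 (2004), 377--405.

\end{thebibliography}

\end{document}
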